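\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}

\title{The measures of maximal entropy of sectional hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em sectional hyperbolic attractor} is a partially hyperbolic attractor whose singularities are hyperbolic and whose central direction expands the area of every plane. For a $C^1$ open and dense set of flows, such attractors are known to have a unique measure of maximal entropy. We decide whether the genericity can be dropped. It can if the central direction is two-dimensional. In that case, for every $C^1$ flow, only finitely many closed orbits can obstruct the uniqueness of equilibrium states. It cannot in any larger central dimension. There we construct smooth attractors with any prescribed finite number of ergodic measures of maximal entropy.
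\end{abstract}

\section{Introduction}

A hyperbolic attractor carries exactly one measure of maximal entropy. The same has long been expected of the Lorenz attractor and of its relatives in higher dimension. Pacifico, Yang and Yang \cite{pyy2} proved it for the classical Lorenz attractor and, in any dimension, for the sectional hyperbolic attractors of a $C^1$ open and dense set of flows. Three-dimensional singular hyperbolic attractors are treated by Leplaideur \cite{le}. See \cite{pyy3,ll} for further progress on singular flows. These works leave open whether {\em every} sectional hyperbolic attractor has a unique measure of maximal entropy. We settle this problem for each dimension of the central direction.

We first fix the terminology. Throughout, $X$ is a $C^1$ vector field on a closed Riemannian manifold $M$, and $\phi_t$ is its flow. A {\em closed orbit} is a singularity or a periodic orbit. An {\em attractor} is a set $\Lambda=\bigcap_{t\ge0}\phi_t(U)$ which is the $\omega$-limit set of one of its points, where $U$ is compact and $\phi_t(U)\subset \operatorname{int}U$ for $t>0$. It is {\em sectional hyperbolic} \cite{mm} if its singularities are hyperbolic and there is a dominated splitting $T_\Lambda M=E^s\oplus E^c$, with $\dim E^c\ge 2$, such that $E^s$ is contracted and the area of every plane in $E^c$ is expanded, both at a uniform exponential rate. For $\dim M=3$ these are the singular hyperbolic attractors of \cite{mpp}, together with the hyperbolic strange attractors.

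The {\em pressure} $P(\varphi)$ of a continuous function $\varphi:\Lambda\to\R$ is the supremum of $h_\mu+\int\varphi\,d\mu$ over the invariant probabilities $\mu$ on $\Lambda$, where $h_\mu$ is the entropy of $\phi_1$. A measure attaining the supremum is an {\em equilibrium state}. For $\varphi=0$ it is a {\em measure of maximal entropy}, and $P(0)=h_{top}(\Lambda)$.

\begin{maintheorem}\label{A}
Let $\Lambda$ be a sectional hyperbolic attractor of a $C^1$ flow with $\dim E^c=2$. There is a finite set ${\cal E}$ of closed orbits in $\Lambda$ with the following property. A H\"older function $\varphi$ has exactly one equilibrium state, unless some orbit of ${\cal E}$ carries an equilibrium state of $\varphi$.
\end{maintheorem}

\begin{maintheorem}\label{B}
For all integers $k\ge2$ and $r\ge1$ there is a $C^\infty$ flow on a closed $(k+3)$-manifold having a sectional hyperbolic attractor, with singularities and with $\dim E^c=k+1$, which has exactly $r$ ergodic measures of maximal entropy. Their supports are pairwise disjoint horseshoes.
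\end{maintheorem}

We give two applications. The first is the answer to the problem above.

\begin{clly}\label{c1}
Let $c\ge2$. All sectional hyperbolic attractors with $\dim E^c=c$ have a unique measure of maximal entropy if and only if $c=2$.
\end{clly}

The second is a condition for uniqueness which does not mention ${\cal E}$.

\begin{clly}\label{c2}
On a sectional hyperbolic attractor of a $C^1$ flow with $\dim E^c=2$, every H\"older function with $\sup\varphi<P(\varphi)$ has a unique equilibrium state. This applies whenever $\sup\varphi-\inf\varphi<h_{top}(\Lambda)$.
\end{clly}

Theorem \ref{B} shows that genericity cannot be removed from \cite{pyy2}, already in dimension five. Theorem \ref{A} overlaps with \cite{le} for smooth three-dimensional flows, where we claim no priority. Its proof is different, and it covers all $C^1$ flows in any ambient dimension.

The proof of Theorem \ref{A} starts from an idea which Morales \cite{mo} used to bound the number of attractors near a singular hyperbolic one. An unstable curve, saturated by stable leaves, catches the dense orbit. It can then be followed until it runs into the stable manifold of a singularity, where its position is under control. When $\dim E^c=2$ that manifold is met from only finitely many sides. We deduce, much as Li and Yorke \cite{ly} did for interval maps, that an unstable curve reaches every invariant measure except finitely many closed orbits. This allows us to glue orbit segments. Theorem \ref{A} then follows by counting, with the estimates of Bowen \cite{bo2} and a decomposition of orbits taken from \cite{ct,bcft}. No Gibbs measure is constructed.

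When $\dim E^c\ge3$ the singularities have unstable manifolds of dimension at least two, and such a manifold can contain a whole Cantor set of orbits asymptotic to a horseshoe. We modify the attractors of Bonatti, Pumari\~no and Viana \cite{bpv} so that some horseshoes can be approached only in this way. Following one of them for a long time then costs a proportional time near a singularity. Speeding up the flow on these horseshoes proves Theorem \ref{B}. Time changes which favor a subsystem appear in \cite{kt}, where the roof functions are merely continuous. The corollaries are proved in the last section.

\section{Preliminaries}

In this section and the next, $\Lambda$ is as in Theorem \ref{A}. The letters $C$ and $c$ denote positive constants. We use the following known facts.

\begin{description}
\item[(F1)] (\cite{am}; see also \cite[Section 2]{ar}.) On $\Lambda$ one has $X\in E^c$. If $U$ is small, $E^s$ extends to a continuous invariant bundle on $U$. It is tangent to an invariant topological foliation, whose local leaves $W^s(x)$ are open $C^1$ discs with $d(\phi_tx,\phi_ty)\le Ce^{-\lambda t}$ for $y\in W^s(x)$, $t\geq 0$. There is a cone field around $E^c$ on $U$, transverse to $E^s$, whose planes we call {\em cu-planes}. For large $t$, $D\phi_t$ maps cu-planes to cu-planes and multiplies their area by at least $ce^{\lambda t}$. Here $\lambda>0$.

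\item[(F2)] (\cite{mpp}, \cite[Section 2]{ar}.) Every singularity in $\Lambda$ has a one-dimensional unstable manifold.

\item[(F3)] (\cite{alm}.) $\Lambda$ contains a periodic orbit $\gamma$ with a transverse homoclinic orbit. In particular $h_{top}(\Lambda)>0$.

\item[(F4)] (\cite{pyy1}.) The map $f=\phi_1$ is entropy expansive on $\Lambda$. Put
$$d_n(x,y)=\max_{0\le t\le n}d(\phi_tx,\phi_ty).$$
By \cite{bo1} the entropy is upper semicontinuous, so equilibrium states exist. Also, by \cite[Theorem 3.5]{bo1} applied to $f^n$, there is $\eps_0>0$ such that $nh_\mu\le H_\mu({\cal P})$ for every invariant $\mu$, every $n$, and every finite Borel partition ${\cal P}$ of $d_n$-diameter at most $\eps_0$.

\item[(F5)] (Liao's flow boxes, \cite[Section 2]{gy}.) Given $N$, there are $\beta,C>0$ such that for every regular $z$ and $t\in[N,2N]$ the following holds. The ball of radius $\beta|X(z)|$ about $z$ is carried into the normal section at $\phi_tz$ by a map $y\mapsto\phi_{\tau(y)}y$, where $\tau$ is $C^1$ and
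$$|\tau(y)-t|\le C\,\frac{d(y,z)}{|X(z)|},\qquad d(\phi_{\tau(y)}y,\phi_tz)\le C\,d(y,z).$$
\end{description}

A {\em u-curve} is a $C^1$ arc $I\subset U$ of regular points whose tangent makes an angle at least $\pi/4$ with $X$ and spans a cu-plane with $X$. Its {\em size} is $\int|X\wedge\dot I|$. On a compact set of regular points, size is comparable to length. We say that $I$ has {\em radius $\rho$ at $z$} if $z$ divides it into two arcs of size $\rho$.

\begin{lemma}\label{double}
There is $N>2$ with the following property. Let $I$ be a u-curve and let $\tau:I\to[N-1,\infty)$ be $C^1$. If the curve $\phi_\tau(I)$ makes an angle at least $\pi/4$ with $X$, then it is a u-curve, and the size of every subarc is at least doubled.
\end{lemma}

\begin{proof}
The image of a tangent vector $v$ is $D\phi_\tau v$ plus a multiple of $X$. Its wedge product with $X$ is therefore $D\phi_\tau X\wedge D\phi_\tau v$, and (F1) applies.
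\end{proof}

Near a regular point of $\Lambda$, the sets $\bigcup_{|t|<\delta}\phi_t(W^s(x))$ cut a small neighborhood, called a {\em box}, into hypersurfaces, called {\em plaques}. The plaques form a topological foliation of codimension one, so they are linearly ordered. The u-curves are uniformly transverse to them. This gives the following property.

\begin{description}
\item[(F6)] Given a compact set $K\subset\Lambda$ of regular points and $w>0$, there is $w'>0$ such that a u-curve of size $w$ starting at $z\in K$ meets all the plaques which pass within $w'$ of $z$ on one side of the plaque of $z$.
\end{description}

For a u-curve $I$, let $O(I)$ be the set of $x\in U$ such that $\phi_tx\in W^s(\phi_{t'}z)$ for some $t,t'\ge0$ and some interior point $z$ of $I$. By transversality $O(I)$ is open. It is a union of plaques in each box, and $x\in O(I)$ if and only if $\phi_tx\in O(I)$ for $t\ge0$. The next observation is due to Morales \cite{mo}.

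\begin{lemma}\label{dense}
Every u-curve $I\subset\Lambda$ has an interior point $q$ with $\omega(q)=\Lambda$.
\end{lemma}

\begin{proof}
The open set $O(I)$ meets $\Lambda$, so it contains a point whose $\omega$-limit set is $\Lambda$. Up to a shift of time, that point is asymptotic to an interior point of $I$.
\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection*{The orbits which an unstable curve misses}

\begin{prop}\label{key}
Let $I\subset\Lambda$ be a u-curve. Then $\Lambda\setminus O(I)$ carries only finitely many ergodic measures, and each of them lies on a closed orbit.
\end{prop}

\begin{proof}
Write $O=O(I)$. Let $V_0$ be a union of small disjoint open balls about the singularities in $\Lambda$, and put $K=\Lambda\setminus V_0$. For $z\in K$, let $\ell(z)$ be the supremum of the sizes, up to $1$, of the u-curves which start at $z$ and lie in $O$.

Take $q$ from Lemma \ref{dense} and a point $z_0\in K$ on its forward orbit. Define $z_{i+1}=\phi_{t_i}z_i$, where $t_i$ is the least $t\ge N$ with $\phi_tz_i\in K$. Each $\ell(z_i)$ is positive because $O$ is open. We claim that
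\begin{equation}\label{width}
\inf_i\ell(z_i)>0 .
\end{equation}
Suppose not. Then along a subsequence we have
$$r_i:=\ell(z_{i+1})<\ell(z_i),\qquad r_i\to0,\qquad z_i\to z,\qquad z_{i+1}\to z^+ .$$
Choose a u-curve $J_i\subset O$ of size $r_i$ starting at $z_i$. It suffices to carry $J_i$ by the flow into a small normal section at $z_{i+1}$, using a $C^1$ time $\tau\ge N-1$ with $\tau(z_i)=t_i$. Indeed, Lemma \ref{double} then gives $\ell(z_{i+1})\ge2r_i$, which is absurd. Passing to a further subsequence, we have two cases.

\medskip\noindent{\bf Case I: the times $t_i$ are bounded.}
The curves $J_i$ shrink to $z$, so the flow box theorem provides $\tau$.

\medskip\noindent{\bf Case II: $t_i\to\infty$.}
The orbit of $z$ stays in $\overline{V_0}$ after time $N$. Hence $z\in W^s(\sigma)$ for a singularity $\sigma$, and $z^+\in W^u(\sigma)$. By (F2), the plaque $P$ of $z$ is an open piece of $W^s(\sigma)$. We may assume that all the $z_i$ lie on the same side $P^+$ of $P$. Every point of $P^+$ close to $z$ passes near $\sigma$ and then follows the branch of $W^u(\sigma)$ through $z^+$. It crosses the normal section at $z_{i+1}$ near $z^+$, after a long time which is a $C^1$ function of the point. So we are done if $J_i$ misses $P$ for some large $i$.

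Otherwise, fix one $J_i$ which meets $P$. It crosses all the plaques between $z_i$ and $P$. Thus $O$ contains every plaque in $P^+$ which is close enough to $P$. For all larger indices we may therefore choose $J_i$ pointing away from $P$, and it still lies in $O$. This proves (\ref{width}).

\medskip
Now let $x\in\Lambda\setminus\overline{V_0}$. The orbit of $z_0$ is dense, so $x=\phi_tx'$ with $0\le t\le N$ and $x'$ a limit of points $z_i$. By (\ref{width}) and (F6), $O$ contains all the plaques on one side of $x'$ up to a distance independent of $x'$. Since $t\le N$, the same holds at $x$, up to a distance $w''>0$ independent of $x$.

Cover $K$ by finitely many boxes of diameter less than $w''$. The set $\Lambda\setminus(O\cup\overline{V_0})$ meets at most two plaques of each box. Indeed, if it met three, the previous paragraph applied on the middle one would put one of the other two inside $O$.

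An ergodic measure on $\Lambda\setminus O$ which is not carried by a singularity gives positive mass to the complement of $\overline{V_0}$. So it gives positive mass to one of these finitely many plaques. All points of a plaque have the same forward time averages, so each plaque accounts for at most one such measure. Finally, a typical point $x$ returns to its plaque, so $\phi_Tx\in W^s(x)$ for some $T>0$. Then $\phi_{jT}x$ is a Cauchy sequence, and the measure lies on a closed orbit.
\end{proof}

\begin{lemma}\label{gamma}
Every u-curve $I\subset\Lambda$ meets $W^s(\gamma)$ at an interior point.
\end{lemma}

\begin{proof}
Infinitely many periodic orbits are homoclinically related to $\gamma$. By Proposition \ref{key}, one of them lies in $O(I)$. So $I$ crosses its stable manifold transversally, and the inclination lemma gives the conclusion.
\end{proof}

Fix a u-curve $I_0\subset W^u(\gamma)$ with an interior point on $\gamma$. Let $\Gamma$ be the union of $\Lambda\setminus O(I_0)$ and the singularities in $\Lambda$. This is a compact invariant set. We define ${\cal E}$ as the set of closed orbits in $\Gamma$. By Proposition \ref{key}, ${\cal E}$ is finite and carries all the ergodic measures on $\Gamma$.

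Say that $I$ {\em flows onto $J$ in time $[a,b]$} if $J=\phi_\tau(I')$ for a subarc $I'\subset I$ and a $C^1$ function $\tau:I'\to[a,b]$.

\begin{lemma}\label{transition}
Let $V$ be an open neighborhood of $\Gamma$ in $\Lambda$. There are $T_1,\rho_1>0$ and a compact set $K_1$ of regular points such that, for every $\rho>0$, there is $T_2$ with the following property. Let $x\in\Lambda\setminus V$, and let $I\subset\Lambda$ be a u-curve of radius $\rho$ at a point where $|X|\ge\rho$. Then $I$ flows, in time $[T_1+1,T_2]$, onto a u-curve of radius $\rho_1$ at a point of $K_1\cap W^s(\phi_tx)$, for some $0\le t\le T_1$.
\end{lemma}

\begin{proof}
For each $x\in\Lambda\setminus V$, some leaf $W^s(\phi_tx)$ meets $W^u(\gamma)$ transversally. By compactness, one bound $t\le T_1$ and one compact piece $W$ of $W^u(\gamma)$ serve for all $x$, with intersections at a definite distance from the boundaries. The same is true for every surface close enough to $W$. Cutting such a surface with the normal section at the point of intersection gives a u-curve of a definite radius $\rho_1$, centered in a fixed compact set $K_1$.

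It remains to show that the orbit of $I$ contains such a surface at a uniformly bounded time. Take any sequence $I_n$ of curves as in the statement. We may assume that their centers converge. By (F6), all the $I_n$ with $n$ large cross a fixed interval of plaques. By Lemma \ref{gamma}, one of these plaques lies in $W^s(\gamma)$. So these curves cross a fixed compact piece of $W^s(\gamma)$, with angles and distances to their endpoints bounded below. The inclination lemma gives a common $T_2$ for them, and allows all the times to exceed $T_1+1$. As the sequence was arbitrary, the lemma follows.
\end{proof}

\subsection*{Good and bad orbit segments}

Let $\varphi$ be H\"older, and assume that no orbit of ${\cal E}$ carries an equilibrium state. Subtracting a constant, we may assume that $P(\varphi)=0$. Put $\Phi_n(x)=\int_0^n\varphi(\phi_tx)\,dt$. A set is {\em $(n,\eps)$-separated} if its points are more than $\eps$ apart for $d_n$. Its {\em weight} is the sum of $e^{\Phi_n}$ over its points. Let $Z_n(A,\eps)$ be the supremum of the weights of the $(n,\eps)$-separated subsets of $A$. By the variational principle,
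\begin{equation}\label{vp}
\limsup_{n\to\infty}\frac1n\log Z_n(\Lambda,\eps)\le0 .
\end{equation}

Given $A$, choose a point which almost maximizes $\Phi_n$, remove its closed $\eps$-ball for $d_n$, and repeat. This produces an $(n,\eps)$-separated set $S\subset A$ and a map $x\mapsto\bar x$ from $A$ to $S$ with
\begin{equation}\label{greedy}
d_n(x,\bar x)\le\eps,\qquad \Phi_n(x)\le\Phi_n(\bar x)+1 .
\end{equation}

Let $C_0$ satisfy $|X(\phi_tx)|\ge e^{-C_0|t|}|X(x)|$ for all $x,t$. Fix $\alpha\in(0,1)$ so small that $\eta=C_0\alpha$ satisfies
$$\eta<\lambda,\qquad e^{4\eta N}\le 4/3 .$$
Let $V$ be an open neighborhood of $\Gamma$. A segment $x,fx,\dots,f^{n-1}x$ is {\em bad} if at least $\alpha n$ of its terms lie in $V$. It is {\em good} if none of its nonempty initial or final subsegments is bad. Let ${\cal B}_n$ and ${\cal G}_n$ be the sets of initial points of bad and good segments of length $n$, with ${\cal B}_0={\cal G}_0=\Lambda$.

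From any segment, remove the longest bad initial part, and then the longest bad final part of what remains. The rest is good, since a concatenation of bad segments is bad. Applying (\ref{greedy}) at scale $\eps/3$ to the three parts, we obtain for every $A\subset\Lambda$
\begin{equation}\label{split}
Z_n(A,\eps)\le e^3\!\!\sum_{p+g+s=n}\!\! Z_p({\cal B}_p,\tfrac\eps3)\,Z_g({\cal G}_g\cap f^pA,\tfrac\eps3)\,Z_s({\cal B}_s,\tfrac\eps3).
\end{equation}

\begin{lemma}\label{bad}
One can choose $V$ so that $\sum_nZ_n({\cal B}_n,\eps)<\infty$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Otherwise, take neighborhoods $V_j$ whose closures decrease to $\Gamma$. For each $j$ the sums $Z_n({\cal B}_n,\eps)$ have nonnegative upper growth rate at some scale. The construction in the proof of the variational principle \cite[Theorem 9.10]{wa} gives an $f$-invariant limit $\nu_j$ of averages along bad segments with
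$$h_{\nu_j}+\int\Phi_1\,d\nu_j\ge0,\qquad \nu_j(\overline{V_j})\ge\alpha .$$
By (F4), a limit $\nu$ of the $\nu_j$ satisfies the first inequality, and $\nu(\Gamma)\ge\alpha$. Then $\int_0^1(\phi_t)_*\nu\,dt$ is an equilibrium state giving positive mass to $\Gamma$. One of its ergodic components is an equilibrium state on an orbit of ${\cal E}$, contrary to our assumption.
\end{proof}

We fix this $V$. If $x\in{\cal G}_n$ and $n\ge1$, then $x\notin V$. Moreover, the term $f^jx$ lies within $\alpha\min(j+1,n-j)$ steps of a term outside $V$. Hence
\begin{equation}\label{speed}
|X(\phi_tx)|\ge c\,e^{-\eta\min(t,\,n-t)},\qquad 0\le t\le n .
\end{equation}

\begin{lemma}\label{glue}
There are integers $G,n_*$ and constants $C,\lambda'>0$ with the following property. Given $x_l\in{\cal G}_{n_l}$ with $n_l\ge n_*$ for $1\le l\le L$, there are $y\in\Lambda$ and times $s_l$ such that $s_1=0$, $\ 0\le s_{l+1}-s_l-n_l\le G$, and
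$$d(\phi_{s_l+t}y,\phi_tx_l)\le Ce^{-\lambda'\min(t,\,n_l-t)},\qquad0\le t\le n_l .$$
\end{lemma}

\begin{proof}
We first follow a single segment. Let $x\in{\cal G}_n$, and let $J$ be a u-curve of radius $\rho_1$ at a point $z\in K_1\cap W^s(\phi_{t_*}x)$, with $t_*\le T_1$. Put $T=n-t_*$. Then
$$|X(\phi_tz)|\ge c_1e^{-\eta(T-t)},\qquad 0\le t\le T,$$
where $c_1>0$ depends only on $V$. For large $t$ this follows from (\ref{speed}), (F1) and $\eta<\lambda$. For bounded $t$ it follows from $z\in K_1$.

Divide $[0,T]$ by times $0=t_0<\dots<t_m=T$ into intervals of length between $N$ and $2N$. Put $z_j=\phi_{t_j}z$ and $r_j=2^{j-m}\rho$, for a small constant $\rho\le c_1$. By the choice of $\eta$,
\begin{equation}\label{small}
\frac{r_j}{|X(z_j)|^2}\le\frac{\rho}{c_1^2}\Big(\frac23\Big)^{m-j}.
\end{equation}
A u-curve of radius $r_j$ at $z_j$ has length at most $Cr_j/|X(z_j)|$. If $\rho$ is small, it therefore lies in the ball of (F5). By Lemma \ref{double} it flows onto a u-curve of radius $r_{j+1}$ at $z_{j+1}$. If $n_*$ is large then $r_0\le\rho_1$. So a subarc $J'\subset J$ flows onto a u-curve of radius $\rho$ at $\phi_Tz$.

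By (F5) and (\ref{small}), a point of $J'$ reaches the $j$-th curve at a time within $C\rho(2/3)^{m-j}$ of $t_j$. It is then within $C\rho(2/3)^{m-j}$ of $z_j$. We take $\rho$ so small that these errors are at most $1$. Together with the contraction of $W^s$, this gives for $y'\in J'$
$$d(\phi_{t-t_*}y',\phi_tx)\le Ce^{-\lambda'\min(t,\,n-t)},\qquad t_*\le t\le n .$$
After enlarging $C$, the inequality also holds for $0\le t\le t_*$.

Now start with a u-curve of radius $\rho$ in $W^u(\gamma)$. Apply Lemma \ref{transition} and the construction above alternately, for $x_1,\dots,x_L$. This gives nested subarcs of the first curve, and any point of the last one shadows all the segments. The gaps lie in $[0,T_2+1]$. Moving that point along its orbit makes $s_1=0$.
\end{proof}

\begin{lemma}\label{count}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $S_l\subset{\cal G}_{n_l}$ be $(n_l,\eps)$-separated, with $n_l\ge n_*$ for $1\le l\le L$, and put $T=\sum_l(n_l+G)$. Then the points given by Lemma \ref{glue} for the tuples in $S_1\times\dots\times S_L$ include a $(T,\eps/2)$-separated set of weight at least
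$$C_\eps^{-L}\prod_l\operatorname{weight}(S_l).$$
\end{lemma}

\begin{proof}
Choose $n_0$ with $Ce^{-\lambda'n_0}<\eps/8$, and $\delta$ with $\delta\sup|X|<\eps/8$. Choose a finite partition of $\Lambda$ such that points of one cell stay $\eps$-close for $|t|\le n_0$. The {\em type} of a tuple consists of the integers $\lfloor s_l/\delta\rfloor$ and the cells of the points $x_l$ and $\phi_{n_l}x_l$. There are at most $(C_\eps')^L$ types.

Two distinct tuples of the same type have entries which are more than $\eps$ apart at some time $t\in[n_0,n_l-n_0]$. Their shadowing points are then more than $\eps/2$ apart at time $s_l+t$. Since $\varphi$ is H\"older, $\Phi_T(y)\ge\sum_l\Phi_{n_l}(x_l)-CL$. It remains to select the type of largest total weight.
\end{proof}

\subsection*{End of the proof}

Apply Lemma \ref{count} with all the $S_l$ equal, and let $L\to\infty$. By (\ref{vp}), $Z_n({\cal G}_n,\eps)$ is bounded in $n$. Then (\ref{split}) and Lemma \ref{bad} give
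\begin{equation}\label{upper}
\sup_nZ_n(\Lambda,\eps)<\infty\qquad\hbox{for every }\eps>0 .
\end{equation}

Suppose that $\varphi$ has more than one equilibrium state. Then it has two distinct ergodic ones, $\mu_0$ and $\mu_1$. Choose a continuous function $\psi$ with $\int\psi\,d\mu_i=i$. Choose $\eps\le\eps_0/2$ such that $\psi$ varies by less than $1/2$ between points at distance at most $\eps$.

Let $\mu$ be either measure, and let $A$ be a Borel set with $\mu(A)\ge1/2$. Let ${\cal P}$ be the partition into the fibers of the maps (\ref{greedy}) for $A$ and for $\Lambda\setminus A$. By (F4) and Jensen's inequality,
\begin{align*}
0=nh_\mu+\int\Phi_n\,d\mu&\le H_\mu({\cal P})+\int\Phi_n\,d\mu\\
&\le1+\log2+\mu(A)\log Z_n(A,\eps)+(1-\mu(A))\log Z_n(\Lambda,\eps).
\end{align*}
Hence $Z_n(A,\eps)\ge c$, by (\ref{upper}). In (\ref{split}) the terms with $p+s>k_0$ contribute less than $c/2$ if $k_0$ is large, by Lemma \ref{bad} and (\ref{upper}). We conclude the following, with $k_0$ and $c'>0$ independent of $A$ and $n$.

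\begin{description}
\item[$(*)$] There are $p,s$ with $p+s\le k_0$ such that, for $g=n-p-s$, the set ${\cal G}_g\cap f^pA$ contains a $(g,\eps/3)$-separated subset of weight at least $c'$.
\end{description}

Fix an integer $m$, and then take $n$ large. Let $A_i$ be the set of points along whose orbit the average of $\psi$ over each window $[an,(a+1)n]$, $0\le a<m$, is within $1/10$ of $i$. By the ergodic theorem, $\mu_i(A_i)\ge1/2$.

For $1\le j<m$, apply $(*)$ to $A_0$ with length $jn$ and to $A_1$ with length $(m-j)n$. Glue the two resulting sets by Lemma \ref{count}. With $T=mn+2G$, we obtain a $(T,\eps/6)$-separated set $Y_j$ of weight at least $c''>0$, where $c''$ does not depend on $j$, $m$ or $n$.

All the shifts of time involved are bounded, and $n$ is large. So along a point of $Y_j$, the average of $\psi$ over the window $a$ is within $1/5$ of $0$ if $a<j$, and within $1/5$ of $1$ if $a\ge j$. By the choice of $\eps$, points of different sets $Y_j$ are more than $\eps$ apart for $d_T$. Therefore
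$$Z_T(\Lambda,\eps/6)\ge(m-1)c''.$$
For large $m$ this contradicts (\ref{upper}), and Theorem \ref{A} is proved. \qed

\section{Proof of Theorem \ref{B}}

\noindent{\bf Step 1: a plug.}
On $\R^k\times[0,1]$ take a smooth field
$$(x,z)\mapsto\big(a(|x|^2,z)\,x,\ b(|x|^2,z)\big)$$
which equals $\partial_z$ outside a compact subset of $\R^k\times(0,1)$. We require that $a\ge0$, that $a>0$ wherever $b\le0$, and that $b(0,\cdot)$ have exactly two zeros $z_1<z_2$, both simple. We also require $a=2$ and $b=z_1-z$ near $(0,z_1)$. Then $(0,z_1)$ is a saddle with eigenvalues $-1,2,\dots,2$, and $(0,z_2)$ is a source.

Off the axis, $|x|$ is nondecreasing, and $z$ increases wherever $|x|$ is stationary. So every forward orbit off the axis leaves through $z=1$. The unstable manifold of the saddle separates the orbits coming from $z=0$ from those coming from the source. Thus the transit map $\Pi$, from $z=0$ to $z=1$, is a diffeomorphism of $\R^k\setminus\{0\}$ onto the complement of a closed ball $H$. We call $H$ the {\em hole}.

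Near the saddle the flow is linear. A point which enters at a small distance $\rho$ from the axis takes time $\frac12\log(1/\rho)+O(1)$. It leaves in the same direction, at a distance from $H$ which is a smooth function of $\sqrt\rho$ with nonzero derivative at $0$. Consequently the transit time $\tau$ and the map $\Pi$ satisfy
\begin{equation}\label{plug}
\|D\Pi^{-1}\|\le C,\qquad \tau(x)\ge c\Big(1+\log^+\frac1{d(\Pi x,H)}\Big).
\end{equation}
By a change of the variable $x$, we can make $H$ any smoothly embedded closed ball, and make the field equal to $\partial_z$ except over a given neighborhood of $H$.

\medskip\noindent{\bf Step 2: an expanding map.}
Let $\mathbb T=\R^k/\mathbb Z^k$, regarded as the unit cube, and let $P=\{x_k=1/2\}$. In the interior of the cube choose open balls $B_1,\dots,B_r$ with disjoint closures, centered on $P$. In each $B_i$ choose a smooth closed ball $H_i\subset\{x_k\le1/2\}$ with a flat face. By this we mean that some round ball $D_i\subset B_i$ centered on $P$ satisfies
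$$D_i\cap H_i=D_i\cap\{x_k\le1/2\}.$$
Let $Y_i$ be a plug over $B_i$ with hole $H_i$.

Let $m$ be a large odd integer and $E(x)=-mx$. Divide $\mathbb T$ into $m^k$ cubic {\em cells} of side $1/m$. Each is mapped affinely onto the unit cube by $E$. Since $k\ge2$, we can choose two disjoint cells $c_i,c_i'\subset D_i$ centered on $P$. On these cells $E$ multiplies the distance to $P$ by $m$ and exchanges the two sides of $P$.

Define a field $Y$ on $\mathbb T\times[0,1]$ as follows. Over each cell, and for each $i$, place the pullback of $Y_i$ by $E$, except that {\em $Y_i$ is omitted over $c_i$ and $c_i'$}. Elsewhere put $Y=\partial_z$. Let $F$ be the transit map of $Y$ followed by $E$. It is a local diffeomorphism off a finite set of {\em singular points}, at most $r$ in each cell. By (\ref{plug}),
$$\|DF^{-1}\|\le C/m,$$
with $C$ independent of $m$. The image of each cell contains $\mathbb T\setminus\bigcup_i H_i$. On
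$$R_i=\{x\in c_i\cup c_i':Ex\in B_i\}$$
we have $F=E$ and $F(R_i)=B_i$. In particular $F$ is onto. The points whose forward orbit stays in $R_i$ form a Cantor set $K_i\subset P$, on which $F$ is the full shift on two symbols.

We claim that $F$ has a dense forward orbit. Let $O$ be the union of the forward images of a nonempty open set. A ball of radius $\rho\le2\sqrt k/m$ contains a bounded number of singular points. So it contains a closed ball of radius $c\rho$ free of them, with $c$ independent of $m$. By lifting paths, the image of the latter contains a ball of radius $cm\rho/C\ge2\rho$. Repeating this, we find a whole cell in $O$. Hence $O\supset\mathbb T\setminus\bigcup_i H_i$.

In particular $O$ contains the part of $R_i$ above $P$. The image of this part is the part of $B_i$ below $P$, which contains the interior of $H_i$. So $O$ is dense, and Baire's theorem proves the claim.

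Finally we change time. Given $\eps>0$, multiply $Y$ by a smooth positive function, equal to $1$ outside a compact subset of $\bigcup_iR_i\times(0,1)$, so that the transit time over each $K_i$ becomes $\eps$. This changes neither $F$ nor the singularities.

\medskip\noindent{\bf Step 3: the attractor.}
Let $\mathbb D\subset\mathbb C$ be the closed unit disc and put $\iota(x)=\sum_{j=1}^k\theta^je^{2\pi ix_j}$. If $\theta>0$ is small, then $|\iota|<1/2$ and $\iota$ is injective on each fiber of $E$. For small $\delta>0$ the map
$$(x,w)\mapsto(Ex,\ \iota(x)+\delta w)$$
is then an embedding of $\mathbb T\times\mathbb D$ into $\mathbb T\times\operatorname{int}\mathbb D$.

On $\mathbb T\times[0,1]\times\mathbb D$ take the field $X=(Y,-Lw)$, with $L$ large. Glue the face $z=1$ into the face $z=0$ by this embedding, using the flow to define the smooth structure. Remove the product of $\mathbb D$ with a small open ball about each source of $Y$, and round the corners. We obtain a compact $(k+3)$-manifold $U$ on whose boundary $X$ points inward. Extend $X$ to the double of $U$, and put $\Lambda=\bigcap_{t\ge0}\phi_t(U)$. The singularities in $\Lambda$ are the hyperbolic saddles lying over the saddles of $Y$.

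{\em The set $\Lambda$ is an attractor.} Let $q\in\mathbb T$ have a dense forward orbit under $F$. Since $F$ is onto, $q$ has a backward orbit, and so some point $\hat q\in\Lambda$ lies over $(q,0)$.

The projection of a point of $\Lambda$ to $\mathbb T\times[0,1]$ cannot come from a source. So it lies on a $Y$-orbit starting at $z=0$, or on the unstable manifold of a saddle. In either case it is accumulated by the projected forward orbit of $\hat q$. Thus, for $x\in\Lambda$ and arbitrarily large $t$, the set $\omega(\hat q)$ meets the disc through $\phi_{-t}x$. It then contains a point within $Ce^{-Lt}$ of $x$. Hence $\omega(\hat q)=\Lambda$.

{\em It is sectional hyperbolic.} The bundle $E^s$ tangent to the discs is invariant and is contracted at rate at least $L$. The derivative cocycle on the quotient by $E^s$ does not depend on $L$. So, for $L$ large, $E^s$ has a continuous invariant complement $E^c$ over $\Lambda$, of dimension $k+1$, and the splitting is dominated.

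Let us compute the Lyapunov exponents of an ergodic measure along $E^c$. At a saddle they are $-1,2,\dots,2$. For any other measure, typical orbits return to $z=0$ with positive frequency, and the return map acts on $E^c/\R X$ as $DF$. So the exponents are $0$ and $k$ positive numbers. In all cases the sum of the two smallest exponents is positive. Equivalently, the continuous subadditive cocycle
$$\log\big\|\big(\wedge^2D\phi_t|_{E^c}\big)^{-1}\big\|$$
has negative growth rate for every ergodic measure. By \cite{sc} its growth rate is uniformly negative. This is the required expansion of area.

\medskip\noindent{\bf Step 4: the entropy.}
Let $\mu$ be an ergodic measure on $\Lambda$ which is not carried by a saddle. It is the suspension of a measure for the return map to $z=0$. That map is a skew product over $F$ with contracting fibers. So, by Abramov's formula,
$$h_\mu=h_\nu(F)\Big/\int\tau\,d\nu,$$
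where $\nu$ is the projected ergodic measure on $\mathbb T$ and $\tau$ is the transit time.

The inverse of $F$ on each cell extends to a contraction of the unit cube, by collapsing each hole to a point. So the partition into cells is generating, and $h_\nu(F)\le k\log m$.

Suppose that $\nu$ is not carried by any $K_i$. Then a typical $F$-orbit visits each $R_i$ in finite runs. Consider a maximal run $x_1,\dots,x_n\in R_i$, preceded by $x_0\notin R_i$. Since $Fx_0=x_1\in B_i$, the point $x_0$ lies in no $R_j$, and it passes through a copy of the plug $Y_i$. On the other hand $d(x_1,P)\le m^{-n}$ and $x_1\in D_i$. Hence $d(x_1,H_i)\le m^{-n}$, and (\ref{plug}) gives
$$\tau(x_0)\ge c(n+1).$$
Every other step outside $\bigcup_iR_i$ takes time at least $c$. Therefore $\int\tau\,d\nu\ge c$, with $c$ independent of $\eps$, and
$$h_\mu\le\frac{k\log m}{c}.$$

The orbits of $\Lambda$ which return over $K_i$ for all positive and negative times form a horseshoe. It is the suspension of the full two-sided shift on two symbols with constant roof $\eps$. It has entropy $(\log2)/\eps$, attained by exactly one measure, which has full support in it. For small $\eps$ this entropy exceeds $k\log m/c$. So these $r$ measures are all the ergodic measures of maximal entropy of $\Lambda$. This proves Theorem \ref{B}. \qed

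\section{Proof of the corollaries}

\noindent{\bf Proof of Corollary \ref{c2}.}
A measure $\mu$ on a closed orbit has zero entropy, so $h_\mu+\int\varphi\,d\mu\le\sup\varphi<P(\varphi)$. Thus no orbit of ${\cal E}$ carries an equilibrium state, and Theorem \ref{A} applies. The last assertion follows from $P(\varphi)\ge h_{top}(\Lambda)+\inf\varphi$. \qed

\medskip\noindent{\bf Proof of Corollary \ref{c1}.}
If $c=2$, then $h_{top}(\Lambda)>0$ by (F3), and Corollary \ref{c2} applies to $\varphi=0$. If $c\ge3$, apply Theorem \ref{B} with $k=c-1$ and $r=2$. \qed

\medskip
We close with a remark on the examples. The bound in Step 4 does not depend on $\eps$. So the ergodic measures with full support can be made to carry an arbitrarily small fraction of the topological entropy. We do not claim that these attractors are robustly transitive. Whether robust transitivity forces uniqueness when $\dim E^c\ge3$ is not decided here.

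\end{document}
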